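# Nelson's hypercontractivity theorem for bosonic Gaussian channels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly when a finite-mode bosonic Gaussian channel is a contraction from $L_p$ to $L_q$ with respect to faithful Gaussian states, for all $1<p\le q<\infty$. The criterion is one matrix inequality, and when it fails the norm is infinite. No symmetry or phase covariance is assumed. This replaces the sufficient times of Liu, Wan and Wu for Gaussian quantum Markov semigroups by exact ones, and it gives all $p$-logarithmic Sobolev constants for $p>1$. It also shows that the Schatten $p\to q$ norms of every Gaussian channel are determined by Gaussian inputs and are multiplicative.

## 1. Introduction

We use the conventions of [LWW]. All systems have finitely many modes, and $W(z)=e^{iR(z)}$, $z\in\mathbb R^{2d}$, are the Weyl operators. Means can be removed by displacements, so Gaussian states and channels are taken to be centered:
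$$\operatorname{Tr}\rho W(z)=e^{-z^{\mathsf T}\Sigma(\rho)z/2},\qquad \Phi(W(z))=e^{-z^{\mathsf T}Cz/2}\,W(Tz).$$
The state $\rho$ is faithful exactly when $\Sigma(\rho)+iJ>0$. In suitable (Williamson) modes one then has $\rho\propto\exp(-2\sum_j b_ja_j^*a_j)$ with $b_j>0$. Correspondingly $\Sigma(\rho)=S^{\mathsf T}\operatorname{diag}(\coth b_j)S$, where $S$ is symplectic and each entry occurs twice.

The weighted norms are $\|Y\|_{p,\rho}=\|\rho^{1/2p}Y\rho^{1/2p}\|_p$. Write $\Sigma(\rho^\theta)$ for the covariance of $\rho^\theta/\operatorname{Tr}\rho^\theta$, and put
$$f_\theta(x)=\frac{\sinh((1-\theta)x)}{\sinh(\theta x)},\qquad 
\Gamma_p(\rho)=\Sigma(\rho^{1/p})-\Sigma(\rho)=S^{\mathsf T}\operatorname{diag}\Big(\frac{f_{1/p}(b_j)}{\sinh b_j}\Big)S .$$
Thus $\Gamma_2$ is the matrix $\Sigma_{\rm KMS}$ of [LWW].

### Previous results

The commutative models are the theorems of Nelson [N] and Lieb [L].

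* Carbone and Sasso [CS] proved hypercontractivity of the one-mode thermal semigroup. Beigi and Rahimi-Keshari [BR] found its sharp logarithmic Sobolev constants. Its exact $p\to q$ times are in [LWW, Prop. 4.4].
* Beigi and Mehrabi [BM] proved that the sharp $2$-logarithmic Sobolev constant, and the resulting hypercontractivity, hold for any number of identical thermal modes.
* For general Gaussian semigroups $T=e^{tZ}$, let $\gamma_{\rm KMS}$ be the largest $\gamma$ with $Z^{\mathsf T}\Gamma_2+\Gamma_2Z\le-\gamma\Gamma_2$. Liu, Wan and Wu [LWW, Thm. 4.8] proved $p\to q$ contractivity for $t\ge\frac{2}{\gamma_{\rm KMS}h_\rho}\log\frac{q-1}{p-1}$, where $h_\rho=O(1/\log d)$. They also gave sufficient times for every Hurwitz drift.
* Gao and Adesso [GA1] proved a sharp relative entropy contraction inequality, which corresponds to the limit $p,q\to\infty$ of our problem. In [GA2] they proved Gaussian optimality for the Schatten $1\to q$ norms of all Gaussian channels.
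* For Schatten norms with $p>1$, see [FL, H] for $p=q$ and [DTG] for the one-mode quantum-limited attenuator and amplifier. The Gaussian optimizer conjectures are surveyed in [DTGA].

### New results

**Theorem 1.** Let $\Phi:\mathcal B(\mathcal H_1)\to\mathcal B(\mathcal H_2)$ be a Gaussian channel with matrix $T$. Let $\rho_2$ and $\rho_1=\Phi_*\rho_2$ be faithful Gaussian states. For $1<p\le q<\infty$,
$$\|\Phi\|_{L_p(\rho_1)\to L_q(\rho_2)}=\begin{cases}1&\text{if }\ T^{\mathsf T}\Gamma_q(\rho_2)\,T\le\Gamma_p(\rho_1),\\ \infty&\text{otherwise.}\end{cases}$$

In particular, hypercontractivity of Gaussian channels tensorizes without loss.

**Corollary 2.** Let $\Phi_t=e^{-t\mathcal L}$ be a Gaussian quantum Markov semigroup with drift $Z$ and faithful invariant Gaussian state $\rho$. Let $1<p\le q<\infty$.

1. $\|\Phi_t\|_{p\to q,\rho}\le1$ if and only if $e^{tZ^{\mathsf T}}\Gamma_qe^{tZ}\le\Gamma_p$.
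2. If $p\le2\le q$, it suffices that $\gamma_{\rm KMS}\,t\ge\log\big(f_{1/q}(b_+)/f_{1/p}(b_+)\big)$, where $b_+=\max_jb_j$. This does not depend on the number of modes.
3. The $p$-logarithmic Sobolev constant of [LWW, §7] is
$$\alpha_p(\mathcal L)=\frac1{4(p-1)}\,\min_{z\ne0}\frac{-2z^{\mathsf T}\Gamma_pZz}{z^{\mathsf T}(\partial_p\Gamma_p)z}.$$

For example, in the numerical two-mode model of [LWW, §6.3], the $2\to4$ inequality holds exactly when $2(t-\operatorname{arsinh}t)\ge\log(1+4/\sqrt3)$. The threshold is $t\approx2.08$, while the sufficient condition there requires $t\approx3.58$.

**Theorem 3.** For every Gaussian channel $\mathcal N$ in the Schrödinger picture and all $1<p\le q<\infty$,
$$\sup_{X\neq0}\frac{\|\mathcal N(X)\|_q}{\|X\|_p}=\sup_{\tau\text{ Gaussian state}}\frac{\|\mathcal N(\tau)\|_q}{\|\tau\|_p}\in(0,\infty].$$
This quantity is multiplicative under tensor products of Gaussian channels.

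Two possible overlaps should be noted. The theorem of [GA2] on Gaussian maps from a Hilbert space into a Schatten class may also yield the range $p\le2\le q$ of Theorem 1. The main work here concerns $2<p<q$ and $p<q<2$. Also, I have not compared the phase-covariant cases with the very recent preprint [Y] on a sharp quantum Young inequality.

### Method

We take a maximizer and show that it satisfies the commutation relations of a thermal state. This is done by interpolating its second-variation inequality with two Cauchy–Schwarz inequalities. The scheme was used for relative entropy in [GA1]. To my knowledge it originates, together with its use of interpolation between weights, in the proof of the entropy photon-number inequality [O].

The new ingredient is Proposition 4, a tensorization theorem for two different finite exponents. It is related in spirit to the local additivity theorem of Gour and Friedland [GF].

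## 2. Tensorization of the second-order condition

A *labelled space* is a finite-dimensional Hilbert space with a self-adjoint operator $x$, its label. A tensor product carries the label $x\otimes1+1\otimes y$. For a positive function $w$, write $\|u\|_w^2=\langle u,w(x)u\rangle$.

Let $0<\theta'\le\theta<1$. A linear map $K:(H,x)\to(H',x')$ has *type* $(\theta,\theta')$ if
$$K^*e^{x'}K\le e^{x},\qquad K^*e^{-x'}K\le e^{-x},\qquad K^*f_{\theta'}(x')K\le f_\theta(x).$$

**Proposition 4.** The tensor product of two maps of type $(\theta,\theta')$ has type $(\theta,\theta')$.

We need three scalar lemmas. For $0<\vartheta<1$ put
$$a_\vartheta(x)=\frac{\sinh^2\vartheta x}{\sinh^2x},\qquad m_\vartheta(x)=\coth x-\vartheta\coth\vartheta x .$$
Then $a_\vartheta'=-2m_\vartheta a_\vartheta$ and $m_\vartheta>0$ on $(0,\infty)$. So $a_\vartheta$ decreases from $\vartheta^2$ to $0$ there. Define $k_\vartheta$ on $(0,\vartheta^2)$ by
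$$k_\vartheta(a_\vartheta(x))=a_{1-\vartheta}'(x)/a_\vartheta'(x).$$

**Lemma 5.** For $0<\theta<\frac12$, the function $k_\theta$ extends to a Stieltjes function $c+\int_{[0,\infty)}(a+s)^{-1}d\nu(s)$, with $c\ge0$ and $\nu\ge0$. Hence, on $(0,\infty)$, $k_\theta$ is nonincreasing, $ak_\theta(a)$ is nondecreasing, and $1/k_\theta$ is positive and operator monotone.

*Proof.* By Krein's criterion [KN, Appendix], it suffices to continue $k=k_\theta$ holomorphically to $\operatorname{Im}a<0$ with $\operatorname{Im}k\ge0$ and $\operatorname{Im}(ak)\le0$.

Let $\Pi=\{s+iy:s>0,\ |y|<\pi\}$, and let $\Pi_+$ be its upper half. For $\vartheta\in\{\theta,1-\theta\}$ let $L_\vartheta=-\frac12\log a_\vartheta$, taken real on $(0,\infty)$. Then $L_\vartheta'=m_\vartheta$.

On $y=\pm\pi$ we have $\operatorname{Re}m_\vartheta\ge\coth s-\vartheta\coth\vartheta s>0$. On the vertical side $\operatorname{Re}m_\vartheta=0$. At the corners its lower limit is nonnegative, because $\operatorname{Re}\coth x>0$. At infinity $m_\vartheta\to1-\vartheta$. The minimum principle gives $\operatorname{Re}m_\vartheta>0$ on $\Pi$. Since $\Pi$ is convex, $L_\theta$ is injective on it.

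On the top side $y=\pi$, we have $\operatorname{Im}L_\vartheta=\pi-\arg\sinh(\vartheta s+i\vartheta\pi)$. Hence, on that side,
$$\operatorname{Im}L_\theta\in(\pi/2,\pi),\qquad \operatorname{Im}L_{1-\theta}\in(0,\pi/2).\tag{1}$$
On the other two sides of $\Pi_+$ the function $L_\theta$ is real, and it tends to infinity at $i\pi$ and at $\infty$. So the open set $L_\theta(\Pi_+)$ has no boundary point in the strip $0<\operatorname{Im}w<\pi/2$. It meets the strip, and therefore contains it. The substitution $x=L_\theta^{-1}(-\frac12\log a)$ now continues $k$ to $\operatorname{Im}a<0$.

Put $\psi_\vartheta=2\operatorname{Im}L_\vartheta-\arg m_\vartheta$, which is a branch of $-\arg(-a_\vartheta')$. As functions of $x\in\Pi_+$,
$$\arg k=\psi_\theta-\psi_{1-\theta},\qquad \arg(ak)=-\arg m_\theta-\psi_{1-\theta}.$$
Both are bounded and harmonic. Both vanish on $(0,\infty)$, and also on $(0,i\pi)$, where $\arg m_\vartheta=\pi/2$. On the top side,
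$$\operatorname{Im}a_\vartheta(s+i\pi)=\sin(2\pi\vartheta)\,\frac{\sinh2\vartheta s}{\sinh2s}\coth s .$$
The factor depending on $s$ has negative derivative. Therefore $\sin\psi_\theta<0<\sin\psi_{1-\theta}$ there. Together with (1) and $|\arg m_\vartheta|<\pi/2$, this forces $\psi_\theta\in(\pi,2\pi)$ and $\psi_{1-\theta}\in(0,\pi)$. Also $\operatorname{Im}m_\theta=-\theta\operatorname{Im}\coth(\theta s+i\theta\pi)>0$.

Thus $\arg k>0>\arg(ak)$ on the top side. By the maximum principle, $\arg k\ge0\ge\arg(ak)$ in $\Pi_+$. For $-\pi<\arg a<0$ this says $0\le\arg k\le-\arg a$, as required. ∎

**Lemma 6.** Let $0<\theta'\le\theta<\frac12$ and $\chi=a_\theta f_\theta/f_{\theta'}$. For real $x,y$ and $u\in[0,1]$,
$$k_\theta\big(u\chi(x)+(1-u)\chi(y)\big)\le k_{\theta'}\big(ua_{\theta'}(x)+(1-u)a_{\theta'}(y)\big).$$

*Proof.* By evenness and continuity we may assume $x,y>0$.

*(i) The case $x=y$.* Differentiate the classical formula
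$$\frac{\sinh\vartheta x}{\sinh x}=\frac{\sin\pi\vartheta}{\pi}\int_0^\infty\frac{\cosh\vartheta v\,dv}{\cosh v+\cosh x}.$$
This gives
$$\frac{k_\vartheta(a_\vartheta(x))}{f_\vartheta(x)}=\frac{(\sqrt{a_{1-\vartheta}})'(x)}{(\sqrt{a_\vartheta})'(x)}=\frac{I(1-\vartheta)}{I(\vartheta)},\qquad I(\vartheta)=\int_0^\infty\frac{\cosh\vartheta v\,dv}{(\cosh v+\cosh x)^2}.$$
The ratio decreases in $\vartheta$. Since $\chi\le a_\theta$ and $ak_\theta(a)$ is nondecreasing,
$$k_\theta(\chi)\le\frac{f_{\theta'}}{f_\theta}\,k_\theta(a_\theta)\le k_{\theta'}(a_{\theta'}).$$

*(ii) $\chi$ is a convex function of $a_{\theta'}$.* Put $\xi=x^2$. From $2\sinh\vartheta x\sinh(1-\vartheta)x=\cosh x-\cosh(1-2\vartheta)x$ we obtain
$$\varrho:=\frac{\chi}{a_{\theta'}}=1+\int_{1-2\theta}^{1-2\theta'}\frac{x}{2\sinh\theta'x}\cdot\frac{\sinh vx}{\sinh(1-\theta')x}\,dv .$$
By the product formula for $\sinh$, the integrand is a positive constant times a product of factors $(1+c\xi)/(1+c'\xi)$ with $0\le c\le c'$. These factors are nonincreasing and log-convex. So $\varrho$ is nonincreasing and convex in $\xi$.

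Next let $P=1/a_{\theta'}$. The partial fraction expansion of $\coth$ gives
$$\frac{dP}{d\xi}=P\,\frac{m_{\theta'}(x)}x=\frac{P}{(\xi+\pi^2)^2}\sum_{n\ge1}\frac{2\pi^2n^2(\theta'^{-2}-1)\,(\xi+\pi^2)^2}{(\xi+\pi^2n^2)(\xi+\pi^2n^2/\theta'^2)} .$$
Each summand increases in $\xi$. So does the prefactor, because $\theta'/n\le1/(n+1)$ and
$$\frac{\sqrt P}{1+\xi/\pi^2}=\frac1{\theta'}\prod_{n\ge1}\frac{1+\xi/(\pi(n+1))^2}{1+\theta'^2\xi/(\pi n)^2}.$$
Thus $P$ is increasing and convex in $\xi$, so $\xi$ is concave in $P$. It follows that $\varrho$ is a convex function of $P$. Hence $\chi=a\,\varrho(1/a)$ is convex in $a=a_{\theta'}$.

*(iii)* Choose $z$ with $a_{\theta'}(z)=ua_{\theta'}(x)+(1-u)a_{\theta'}(y)$. By (ii), $u\chi(x)+(1-u)\chi(y)\ge\chi(z)$. Since $k_\theta$ is nonincreasing, (i) at $z$ finishes the proof. ∎

For positive $s,v,w$ define $H_s(v,w)$ by $\frac1{H_s+s}=\frac12\big(\frac1{v+s}+\frac1{w+s}\big)$. Equivalently,
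$$H_s(v,w)=\min_{z\in\mathbb C}\Big(\tfrac12v|1+z|^2+\tfrac12w|1-z|^2+s|z|^2\Big).\tag{2}$$
Put
$$A_\pm=e^{\pm x}f_\vartheta(y),\quad B_\pm=f_\vartheta(x)e^{\pm y},\quad M=f_\vartheta(x)f_\vartheta(y),\quad F=f_\vartheta(x+y).\tag{3}$$
For $\vartheta<\frac12$ define $t>0$ by
$$\frac Mt=\int_0^1k_\vartheta\big(ua_\vartheta(x)+(1-u)a_\vartheta(y)\big)\,du .\tag{4}$$

**Lemma 7.** For $0<\vartheta<\frac12$, we have $F=H_t\big(H_M(A_+,B_-),\,H_M(A_-,B_+)\big)$.

*Proof.* By continuity assume $|x|\ne|y|$. Then
$$\frac Mt=\frac{a_{1-\vartheta}(x)-a_{1-\vartheta}(y)}{a_\vartheta(x)-a_\vartheta(y)}.$$
This exceeds $1$, because $a_{1-\vartheta}-a_\vartheta=\sinh((1-2\vartheta)x)/\sinh x$ decreases in $|x|$.

Let $\phi(w)=w/(w+M)$, $l_\pm=\phi(A_\pm)$ and $n_\pm=\phi(B_\pm)$. The identity
$$e^{\pm x}+f_\vartheta(x)=e^{\pm\vartheta x}\sinh x/\sinh\vartheta x\tag{5}$$
gives $l_\pm=e^{\pm(1-\vartheta)x}\sqrt{a_\vartheta(x)}$ and $1-l_\pm=e^{\mp\vartheta x}\sqrt{a_{1-\vartheta}(x)}$. The same formulas with $y$ hold for $n_\pm$. Therefore
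$$\frac FM=\frac{l_+n_+-l_-n_-}{(1-l_-)(1-n_-)-(1-l_+)(1-n_+)},\qquad 
\frac tM=\frac{l_+l_--n_+n_-}{(1-l_+)(1-l_-)-(1-n_+)(1-n_-)} .$$
Equivalently,
$$\phi(F)=\frac{l_+n_+-l_-n_-}{l_++n_+-l_--n_-},\qquad \phi(-t)=\frac{l_+l_--n_+n_-}{l_++l_--n_+-n_-}<0 .$$

Both fractions are covariant under a common translation of $l_\pm,n_\pm$. Replace $\phi$ by $\zeta=\phi-\phi(-t)$, and now let $l_\pm,n_\pm>0$ denote the values of $\zeta$. The second formula becomes $l_+l_-=n_+n_-$. So $l_+=\sigma n_-$ and $n_+=\sigma l_-$ for some $\sigma>0$. The first formula becomes
$$\zeta(F)=\frac{(1+\sigma)l_-n_-}{l_-+n_-}=\frac{(l_++n_-)(l_-+n_+)}{l_++n_-+l_-+n_+}.$$
This is the harmonic mean of $\frac12(l_++n_-)$ and $\frac12(l_-+n_+)$. The Möbius map $\zeta$ has its pole at $-M$ and its zero at $-t$. It therefore turns $H_M$ into the arithmetic mean and $H_t$ into the harmonic mean. ∎

*Proof of Proposition 4.* Let $K=K_1\otimes K_2$. The two exponential conditions are immediate.

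A *weight* is a pair $w=(w^{\rm in},w^{\rm out})$ of positive functions of the two commuting labels $x,y$. Call it *admissible* if $K^*w^{\rm out}K\le w^{\rm in}$. We read (3) and (4) as weights, with $\vartheta=\theta$ on the input and $\vartheta=\theta'$ on the output. Then $A_\pm,B_\pm,M$ are admissible, and we must show that $F$ is.

The following operations preserve admissibility.

* Taking positive combinations or positive pointwise limits, increasing $w^{\rm in}$, and decreasing $w^{\rm out}$.
* Forming $H_s(v,w)$ from admissible $s,v,w$. Indeed, (2) gives
$$\|\xi\|^2_{H_s(v,w)}=\min_\eta\big(\tfrac12\|\xi+\eta\|_v^2+\tfrac12\|\xi-\eta\|_w^2+\|\eta\|_s^2\big).$$
If $\eta$ is optimal for $\xi$ on the input, use $K\eta$ for $K\xi$ on the output.
* Forming parallel sums $(v^{-1}+w^{-1})^{-1}=\min_z(v|z|^2+w|1-z|^2)$, by the same argument. Hence also forming harmonic averages.
* Forming $w\,g(v/w)$ with $g$ positive and operator monotone on $(0,\infty)$. By Löwner's theorem this is a limit of positive combinations of $v$, $w$ and parallel sums of their multiples.

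*Case $\theta'\le\frac12\le\theta$.* For $\vartheta\le\frac12$, the function $f_\vartheta$ is even and nondecreasing on $[0,\infty)$. On that half-line,
$$f_\vartheta(x)e^{-(1-2\vartheta)x}=\frac{1-e^{-2(1-\vartheta)x}}{1-e^{-2\vartheta x}}$$
is nonincreasing with limit $1$. Hence $f_\vartheta(x+y)\le f_\vartheta(x)f_\vartheta(y)$. Since $f_{1-\vartheta}=1/f_\vartheta$, the reverse inequality holds for $\vartheta\ge\frac12$. So $F^{\rm out}\le M^{\rm out}$ and $M^{\rm in}\le F^{\rm in}$, and $F$ is admissible.

*Case $\theta'\le\theta<\frac12$.* For fixed $c\in(0,1)$, the function
$$\frac{w^c-1}{w-1}=\frac{\sin\pi c}\pi\int_0^\infty\frac{s^c\,ds}{(s+1)(s+w)}$$
is Stieltjes. So the positive function $g_c(w)=\frac{w-1}{w^c-1}-1$ is operator monotone. Therefore $A_-\,g_c(A_+/A_-)=f_c(x)f_\vartheta(y)$ is admissible.

Let $h=a_\theta f_\theta$, with the same $\theta$ on the input and the output. By (5),
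$$1/h=e^x+e^{-x}+1/f_\theta+1/f_{1-\theta}.$$
So $U=h(x)f_\vartheta(y)$ is a parallel sum of four admissible weights. The same holds for $V=f_\vartheta(x)h(y)$. By Lemma 5, the weight $\tilde t$ defined by
$$\frac1{\tilde t}=\int_0^1\frac1M\,k_\theta\Big(\frac{uU+(1-u)V}M\Big)du$$
is admissible.

On the input, $U/M=a_\theta(x)$ and $V/M=a_\theta(y)$, so $\tilde t^{\rm in}=t^{\rm in}$. On the output, $U/M=\chi(x)$ and $V/M=\chi(y)$, so $\tilde t^{\rm out}\ge t^{\rm out}$ by Lemma 6. Thus $t$ is admissible. By Lemma 7, so is $F$.

*Case $\frac12<\theta'\le\theta$.* The inequality $K^*w'K\le w$ is equivalent to $Kw^{-1}K^*\le w'^{-1}$. So a map has type $(\theta,\theta')$ exactly when its adjoint has type $(1-\theta',1-\theta)$. Apply the previous case to the adjoints. ∎

## 3. The bipartite inequality

**Theorem 8.** Let $\omega$ be a Gaussian state on $\mathcal H_1\otimes\mathcal H_2$ with faithful marginals $\rho_1,\rho_2$. Let $\theta_i=1/p_i\in(0,1)$ satisfy $\theta_1+\theta_2\ge1$. The best constant $C$ in
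$$|\operatorname{Tr}\omega(Y_1\otimes Y_2)|\le C\,\|Y_1\|_{p_1,\rho_1}\|Y_2\|_{p_2,\rho_2}$$
equals $1$ if
$$\Sigma(\omega)\le\Sigma(\rho_1^{\theta_1})\oplus\Sigma(\rho_2^{\theta_2}),\tag{6}$$
and is infinite otherwise.

We also write $\omega(Y)$ for $\operatorname{Tr}\omega Y$.

### 3.1 Preliminaries

Call a bilinear form $E$ on two labelled spaces *good* if $|E(u,v)|\le\|u\|_{w_1}\|v\|_{w_2}$ for each of the pairs
$$(w_1,w_2)=(e^x,e^{-x}),\qquad(e^{-x},e^x),\qquad(f_{\theta_1},f_{\theta_2}).$$
In orthonormal eigenbases write $E(u,v)=v^{\mathsf T}Ku$. Then $E$ is good exactly when $K$ has type $(\theta_1,1-\theta_2)$. By Proposition 4, **the tensor product of good forms is good**.

Our labelled spaces will consist of operators. The adjoint will be an antiunitary reversing the label, and $E$ will be real on self-adjoint pairs. Since $f_\theta$ is even, $\|u'+iu''\|_{f_\theta}^2=\|u'\|_{f_\theta}^2+\|u''\|_{f_\theta}^2$ for self-adjoint $u',u''$. So the third bound need only be checked on self-adjoint elements.

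Work in Williamson modes on each side, and drop the index $i$ when it is clear. Put
$$R_j=\sqrt{2\sinh b_j}\;a_j,\qquad R_{-j}=R_j^*,\qquad b_{-j}=-b_j .$$
For $\alpha,\gamma\in\{\pm1,\dots,\pm d\}$ we have
$$\rho^sR_\alpha=e^{2sb_\alpha}R_\alpha\rho^s,\qquad \operatorname{Tr}\rho R_\alpha R_\gamma^*=\delta_{\alpha\gamma}e^{b_\alpha},\qquad [R_\alpha,R_\gamma^*]=2\delta_{\alpha\gamma}\sinh b_\alpha.\tag{7}$$
The complex linear fields form a labelled space, with orthonormal basis $R_\alpha$ and labels $b_\alpha$. Since $\sinh b\,(\coth\theta b-\coth b)=f_\theta(b)$,
$$\|R(z)\|_{f_{1/p}}^2=z^{\mathsf T}\Gamma_p(\rho)z .\tag{8}$$

Let $G$ be the form with matrix $G_{\alpha\gamma}=\omega(R_\alpha\otimes R_\gamma)$. It satisfies the two exponential bounds by Cauchy–Schwarz and (7). By (8), the third bound is equivalent to (6). Hence **(6) holds exactly when $G$ is good**.

We also use the normal-ordering identity for one mode. With $W(v)=e^{va^*-\bar va}$ and $w=(1-e^{-s})v$,
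$$W(v)e^{-sa^*a}W(v)^*=e^{-(1-e^{-s})|v|^2}\,e^{wa^*}e^{-sa^*a}e^{\bar wa}.\tag{9}$$

The next lemma is known [SLW]. We include a short proof.

**Lemma 9.** If $\tau,\tau'$ are faithful Gaussian states with $\Sigma(\tau)<\Sigma(\tau')$, then $\tau\le c\tau'$ for some $c$.

*Proof.* We have $\tau'=\int W(v)\tau W(v)^*g(v)\,dv$ for a Gaussian density $g>0$. Let $\xi$ be a finite vector in the Williamson basis of $\tau$. By (9),
$$\langle\xi,\tau'\xi\rangle=\int\|\tau^{1/2}e^{\bar w\cdot a}\xi\|^2g_1(v)\,dv,$$
where $g_1>0$ is continuous and independent of $\xi$. The vector inside the norm is a polynomial in $\bar v$. So the average of its squared norm over the unit ball is at least $\|\tau^{1/2}\xi\|^2$. ∎

### 3.2 Necessity of (6)

Suppose $C<\infty$. In the variables $\rho_i^{\theta_i/2}Y_i\rho_i^{\theta_i/2}$, the form extends boundedly to the Schatten classes $S_{p_1}\times S_{p_2}$.

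Fix $z=(z_1,z_2)$. The functions $X_i(\zeta)=\rho_i^{\theta_i/2}e^{\zeta R(z_i)}\rho_i^{\theta_i/2}$ are entire in $S_{p_i}$, because $\|R(z_i)^n\rho_i^s\|\le c^n\sqrt{n!}$ for fixed $s>0$. For imaginary $\zeta$, the value of the form on $(X_1(\zeta),X_2(\zeta))$ is $\exp(\zeta^2z^{\mathsf T}\Sigma(\omega)z/2)$. By analyticity this also holds at $\zeta=1$.

By (9), $X_i(1)$ is a positive multiple of a Weyl conjugate of $\rho_i^{\theta_i}$. Comparing traces gives $\|X_i(1)\|_{p_i}=\exp(z_i^{\mathsf T}\Sigma(\rho_i^{\theta_i})z_i/2)$. Thus
$$z^{\mathsf T}\Sigma(\omega)z\le\sum_iz_i^{\mathsf T}\Sigma(\rho_i^{\theta_i})z_i+2\log C$$
for every $z$. Scaling $z$ gives (6).

### 3.3 Sufficiency of (6)

Assume (6). Taking $Y_i=1$ shows $C\ge1$.

Call an operator *rapid* if its number-basis entries are $O(e^{-\delta(|m|+|n|)})$ for some $\delta>0$. Rapid operators are trace class, and they stay rapid when multiplied by linear fields. If $0\le X\le c\rho^\delta$ with $\delta>0$, then $X$ is rapid.

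**Step 1: regularization.** For $0<r<1$, let $\omega_r$ be the Gaussian state with covariance
$$r\Sigma(\omega)+(1-r)\big(\Sigma(\rho_1)\oplus\Sigma(\rho_2)\big).$$
It is faithful, has marginals $\rho_i$ and correlation form $rG$, and satisfies (6) strictly. As $r\to1$ it converges to $\omega$ in trace norm. So it suffices to prove $C\le1$ for $\omega_r$.

For small $\varepsilon>0$, Lemma 9 gives $\omega_r\le c\,\rho_1^{\theta_1+\varepsilon}\otimes\rho_2^{\theta_2+\varepsilon}$. Hence
$$\omega_r=Q\Omega Q,\qquad Q=\rho_1^{\theta_1/2}\otimes\rho_2^{\theta_2/2},\qquad 0\le\Omega\le c(\rho_1\otimes\rho_2)^\varepsilon .$$

The rapid operator $\Omega$ is injective. To see this, let $\mathcal D$ be the span of the number basis. Apply the first relation of (7) to $Q$, and to $\omega_r$ in its own Williamson modes. For each linear field $R$ this yields a linear field $R'$ with $R\Omega=\Omega R'$ on $\mathcal D$. So $\Omega\mathcal D$ is invariant under all fields. It consists of entire vectors for them, so its closure is invariant under the Weyl operators. By irreducibility it is dense.

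Let $\mathcal B(X_1,X_2)=\operatorname{Tr}\Omega(X_1\otimes X_2)$, and let $\kappa$ be the norm of $\mathcal B$ on $S_{p_1}\times S_{p_2}$. We must show $\kappa=1$.

**Step 2: a maximizer.** We have $|\operatorname{Tr}\Omega X|^2\le\operatorname{Tr}\Omega|X|\cdot\operatorname{Tr}\Omega|X^*|$, so positive $X_i$ suffice to compute $\kappa$. Since $\Omega$ is a trace-norm limit of finite matrices, $\mathcal B$ is jointly weakly continuous on the unit balls. So $\kappa=\mathcal B(\mu_1^{\theta_1},\mu_2^{\theta_2})$ for some states $\mu_i$. Equality in Hölder's inequality gives
$$\mathcal B(X,\mu_2^{\theta_2})=\kappa\operatorname{Tr}\mu_1^{1-\theta_1}X,\qquad \mathcal B(\mu_1^{\theta_1},X)=\kappa\operatorname{Tr}\mu_2^{1-\theta_2}X.\tag{10}$$
By (10) and Step 1, each $\mu_i$ is faithful and $\mu_i^{1-\theta_i}\le c'\rho_i^\varepsilon$. By the Löwner–Heinz inequality and $\mu_i\le1$, every power $\mu_i^s$ with $s>0$ is rapid. In particular, the eigenvectors of $\mu_i$ lie in the domain of all fields.

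On each side write $\mu=\sum_k\lambda_k|e_k\rangle\langle e_k|$. From now on matrix entries refer to this basis. Put
$$x_{kl}=\tfrac12\log(\lambda_k/\lambda_l),\qquad \hat X_{kl}=(\lambda_k\lambda_l)^{1/4-\theta/2}X_{kl}.$$

**Step 3: the second variation.** Let $\mathcal V_i^N$ be the space of operators supported on $e_1,\dots,e_N$ with $\operatorname{Tr}\mu^{1-\theta}X=0$. Give it the Euclidean norm of $\hat X$, and let its label be multiplication by $x_{kl}$. The constraint involves only diagonal entries, so the label preserves the space.

We claim that $\mathcal B/\kappa$ is good on $\mathcal V_1^N\times\mathcal V_2^N$.

By (10),
$$\pi=\kappa^{-1}(\mu_1^{\theta_1/2}\otimes\mu_2^{\theta_2/2})\,\Omega\,(\mu_1^{\theta_1/2}\otimes\mu_2^{\theta_2/2})$$
is a state with marginals $\mu_i$. If $X_i=\mu_i^{\theta_i/2}Y_i\mu_i^{\theta_i/2}$, then $\mathcal B(X_1,X_2)/\kappa=\pi(Y_1\otimes Y_2)$. Moreover $\operatorname{Tr}\mu YY^*=\|X\|_{e^x}^2$ and $\operatorname{Tr}\mu Y^*Y=\|X\|^2_{e^{-x}}$. So Cauchy–Schwarz for $\pi$ gives the two exponential bounds.

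For self-adjoint $X\in\mathcal V^N$, the divided-difference formula for the Hessian of a trace function gives
$$\|\mu^\theta+sX\|_p=1+\frac{s^2}2\sum_{k,l}\frac{\lambda_k^{1-\theta}-\lambda_l^{1-\theta}}{\lambda_k^\theta-\lambda_l^\theta}|X_{kl}|^2+O(s^3)=1+\frac{s^2}2\|X\|_{f_\theta}^2+O(s^3).\tag{11}$$
By (10),
$$\mathcal B(\mu_1^{\theta_1}+s_1X_1,\ \mu_2^{\theta_2}+s_2X_2)=\kappa+s_1s_2\,\mathcal B(X_1,X_2).$$
This is at most $\kappa$ times the product of the two norms. Comparing second-order terms gives the third bound and proves the claim.

**Step 4: Gaussian integration by parts.** On rapid operators define
$$D^s_\alpha X=\frac{e^{sb_\alpha}XR_\alpha^*-e^{-sb_\alpha}R_\alpha^*X}{2\sinh b_\alpha},\qquad 
(D^s_\alpha)^\dagger X=\frac{e^{sb_\alpha}XR_\alpha-e^{-sb_\alpha}R_\alpha X}{2\sinh b_\alpha}.$$
These are adjoint for the Hilbert–Schmidt product. We claim that for all rapid $X_1,X_2$,
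$$r\sum_\alpha G_{\alpha\gamma}\,\mathcal B(D_\alpha^{\theta_1}X_1,X_2)=\mathcal B\big(X_1,(D_\gamma^{1-\theta_2})^\dagger X_2\big).\tag{12}$$

First take $X_i=\rho_i^{\theta_i/2}Y_i\rho_i^{\theta_i/2}$, where $Y_1=\exp\sum u_\alpha R_\alpha$ and $Y_2=\exp\sum v_\gamma R_\gamma$ are Weyl operators. By (7), $D_\alpha^{\theta_1}X_1=u_\alpha X_1$, and the right side of (12) equals
$$\omega_r\Big(Y_1\otimes\frac{e^{b_\gamma}Y_2R_\gamma-e^{-b_\gamma}R_\gamma Y_2}{2\sinh b_\gamma}\Big).$$
Wick's formula gives
$$\omega_r(Y_1\otimes Y_2R_\gamma)=\Big(r\sum_\alpha u_\alpha G_{\alpha\gamma}+e^{-b_\gamma}v_{-\gamma}\Big)\,\omega_r(Y_1\otimes Y_2).$$
For $R_\gamma Y_2$ the same holds with $e^{b_\gamma}$ in place of $e^{-b_\gamma}$. The terms containing $v_{-\gamma}$ cancel, and (12) follows for these $X_i$.

In general, the difference of the two sides of (12) is $\operatorname{Tr}\Omega'(X_1\otimes X_2)$ for a fixed rapid operator $\Omega'$. We have shown that $Q\Omega'Q$ has zero characteristic function. Hence $\Omega'=0$, which proves (12).

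**Step 5: the maximizer is the reference state.** Let $Z_\alpha^i=D_\alpha^{\theta_i}\mu_i^{\theta_i}$, which is rapid. We have
$$(D_\alpha^s\mu^s)_{kl}=(\lambda_k\lambda_l)^{s/2}\,\frac{\sinh\big(s(b_\alpha+x_{kl})\big)}{\sinh b_\alpha}\,(R_\alpha^*)_{kl}.$$
Take $X_1=\mu_1^{\theta_1}$ and $X_2=X$ in (12). By (10), the right side is $\kappa\langle D_\gamma^{1-\theta_2}\mu_2^{1-\theta_2},X\rangle_{\rm HS}$. Comparing the entries for $s=1-\theta_2$ and $s=\theta_2$, we obtain, for every rapid $X$,
$$\frac r\kappa\sum_\alpha G_{\alpha\gamma}\,\mathcal B(Z_\alpha^1,X)=\sum_{k,l}f_{\theta_2}(b_\gamma+x_{kl})\,\overline{(\hat Z_\gamma^2)_{kl}}\,\hat X_{kl}.\tag{13}$$
The sum converges absolutely. The same identity holds with the two systems exchanged.

Let $m_\alpha^i=\operatorname{Tr}\mu_i^{1-\theta_i}Z_\alpha^i$. With $X=\mu_2^{\theta_2}$, identity (13) reads
$$r\sum_\alpha G_{\alpha\gamma}m_\alpha^1=f_{\theta_2}(b_\gamma)\overline{m_\gamma^2}.$$
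This and its mirror image give $\|m^1\|^2_{f_{\theta_1}}=\|m^2\|^2_{f_{\theta_2}}=rG(m^1,m^2)$. Since $G$ is good and $r<1$, we conclude that $m^1=m^2=0$.

Now put
$$n_i^2=\sum_{\alpha,k,l}f_{\theta_i}(b_\alpha+x_{kl})\,|(\hat Z_\alpha^i)_{kl}|^2 .$$
Take $X=Z_\gamma^2$ in (13) and sum over $\gamma$. Together with the mirror identity this gives
$$n_1^2=n_2^2=\frac r\kappa\sum_{\alpha,\gamma}G_{\alpha\gamma}\,\mathcal B(Z_\alpha^1,Z_\gamma^2)<\infty.\tag{14}$$

Compress each $Z_\alpha^i$ to $e_1,\dots,e_N$, and adjust its $(1,1)$ entry so that the result lies in $\mathcal V_i^N$. The adjustment tends to zero because $m^i=0$. So these approximants converge to $Z_\alpha^i$ in trace norm, and their weighted norms converge to $n_i$.

By Step 3 and Proposition 4, the form $G\otimes(\mathcal B/\kappa)$ is good, with labels $b_\alpha+x_{kl}$. Letting $N\to\infty$, the right side of (14) is at most $rn_1n_2$. Hence $n_1=n_2=0$, and all $Z_\alpha^i$ vanish.

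Thus $X=\mu^\theta$ satisfies
$$a_jX=e^{-2\theta b_j}Xa_j,\qquad Xa_j^*=e^{-2\theta b_j}a_j^*X .$$
The first relation shows that $X$ maps the vacuum to a multiple of itself. The second then gives $X\propto\rho^\theta$. So $\mu_i=\rho_i$ and $\kappa=\operatorname{Tr}\omega_r=1$. This proves Theorem 8. ∎

## 4. Proofs of the main results

### Proof of Theorem 1

Use Williamson modes. The vector $\psi=\sum_n\rho_2^{1/2}|n\rangle\otimes|n\rangle$ is Gaussian. So $\omega=(\Phi_*\otimes\mathrm{id})(|\psi\rangle\langle\psi|)$ is a Gaussian state with marginals $\rho_1,\rho_2$, and
$$\omega(Y_1\otimes Y_2)=\operatorname{Tr}\big(\rho_2^{1/2}\Phi(Y_1)\rho_2^{1/2}Y_2^{\mathsf T}\big).$$
By Schatten duality, $\|\Phi\|_{p\to q}$ is the constant of Theorem 8 with $\theta_1=1/p$ and $\theta_2=1-1/q$.

We have $R_\gamma^{\mathsf T}=R_\gamma^*$ and $\operatorname{Tr}(\rho^{1/2}R_{\gamma'}\rho^{1/2}R_\gamma^*)=\delta_{\gamma\gamma'}$. Hence $G(u,v)=v^{\mathsf T}Ku$, where $K$ is the map $R(z)\mapsto R(Tz)$. Condition (6) therefore says $K^*f_{1/q}K\le f_{1/p}$. By (8), this is $T^{\mathsf T}\Gamma_q(\rho_2)T\le\Gamma_p(\rho_1)$. ∎

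### Proof of Corollary 2

Part 1 is Theorem 1 with $T=e^{tZ}$.

For part 2, note that $f_{1/q}$ is nondecreasing and $f_{1/p}$ is nonincreasing on $(0,\infty)$. So $\Gamma_q\le f_{1/q}(b_+)\Gamma_2$ and $\Gamma_p\ge f_{1/p}(b_+)\Gamma_2$. Combine these with $e^{tZ^{\mathsf T}}\Gamma_2e^{tZ}\le e^{-\gamma_{\rm KMS}t}\Gamma_2$.

For part 3, the definition in [LWW, §7] is equivalent to
$$4(p-1)\alpha_p=\inf_X\frac{-\partial_t\|\Phi_tX\|_{p,\rho}\big|_{t=0}}{\partial_p\|X\|_{p,\rho}}.$$
Here $X$ ranges over the bounded, uniformly positive, nonconstant operators in the differentiability class specified there. Let $c_p$ be the minimum in part 3. Both $\alpha_p$ and $c_p$ are nonnegative, by $L_p$-contractivity and part 1.

If $0<c<c_p$, then for small $t$
$$e^{tZ^{\mathsf T}}\Gamma_{p+ct}\,e^{tZ}=\Gamma_p+t\big(Z^{\mathsf T}\Gamma_p+\Gamma_pZ+c\,\partial_p\Gamma_p\big)+O(t^2)\le\Gamma_p .$$
So $\|\Phi_tX\|_{p+ct,\rho}\le\|X\|_{p,\rho}$. Differentiating at $t=0$ and letting $c\uparrow c_p$ gives $4(p-1)\alpha_p\ge c_p$.

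For the converse we use the test operators of [LWW, §7]. Take $X=1+\epsilon Y_N$, where $Y_N$ is $R(z)$ compressed to at most $N$ particles. Define, with the eigenvalues and eigenbasis of $\rho$,
$$Q_p(Y,Y')=\sum_{k,l}f_{1/p}(x_{kl})(\lambda_k\lambda_l)^{1/2}\,\overline{Y_{kl}}\,Y'_{kl}.$$
Both $Y_N$ and $\mathcal LY_N$ are finite self-adjoint matrices of mean zero. By (11), the quotient tends to $2Q_p(Y_N,\mathcal LY_N)/\partial_pQ_p(Y_N,Y_N)$ as $\epsilon\to0$.

The generator has finite bandwidth and polynomially growing coefficients. So $\mathcal LY_N$ agrees with $\mathcal LR(z)=-R(Zz)$ on the support of $Y_N$, except in a strip of fixed width at the cutoff. That strip contributes exponentially little. By (8), the limit as $N\to\infty$ is $-2z^{\mathsf T}\Gamma_pZz/z^{\mathsf T}(\partial_p\Gamma_p)z$. Minimizing over $z$ gives $4(p-1)\alpha_p\le c_p$. ∎

### Proof of Theorem 3

Let $p_1,p_2$ be as in Theorem 8, and let $\Omega$ be a bipartite Gaussian state. Let $\|\Omega\|_*$ be the norm of $\operatorname{Tr}\Omega(X_1\otimes X_2)$ on $S_{p_1}\times S_{p_2}$. Let $\kappa$ be the corresponding supremum over Gaussian $X_i$.

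We first show that $\|\Omega\|_*=\kappa$ and that $\|\cdot\|_*$ is multiplicative. Both quantities are continuous in trace norm, so we may assume that $\Omega$ is faithful.

*The Gaussian supremum is attained.* Let $\tau_V$ be the Gaussian state with covariance $V$ and symplectic eigenvalues $s_j$. We use the standard formulas
$$\operatorname{Tr}\tau_U\tau_V=\det\big(\tfrac{U+V}2\big)^{-1/2},\qquad \|\tau_V\|_p=\prod_j\frac{2}{((s_j+1)^p-(s_j-1)^p)^{1/p}}\ge c(\det V)^{-\frac12(1-\frac1p)} .$$
They bound the Gaussian quotient by $c'\prod_i\det(1+V_i)^{-1/(2p_i)}$. So $\kappa$ is attained at some $X_i\propto\tau_{V_i}$ with $\|X_i\|_{p_i}=1$.

*The maximizers are faithful.* Otherwise some $X_i$ has a vacuum factor in its Williamson modes. Replace that factor by $\sum_n\delta^n|n\rangle\langle n|$. The norm changes by $O(\delta^{p_i})$. Since $\Omega$ is faithful, the pairing increases by at least a positive multiple of $\delta$. This contradicts maximality.

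*The maximizers are stationary.* The operator $Y=\kappa^{-1}\operatorname{Tr}_2\Omega(1\otimes X_2)$ is a multiple of some $\tau_U$, and $X_1^{p_1-1}$ is a multiple of some $\tau_{U'}$. Both
$$\operatorname{Tr}(Y\tau_V)/\|\tau_V\|_{p_1}\qquad\text{and}\qquad\operatorname{Tr}(X_1^{p_1-1}\tau_V)/\|\tau_V\|_{p_1}$$
are maximal at the interior point $V=V_1$. They are smooth there, since $\log\|\tau_V\|_{p_1}$ is the trace of an analytic function of $iJV$. Equating logarithmic gradients gives $(U+V_1)^{-1}=(U'+V_1)^{-1}$. Since $\operatorname{Tr}YX_1=1$, we get $Y=X_1^{p_1-1}$. The same argument applies to the second system.

*Conclusion for $\Omega$.* Put $\omega=\kappa^{-1}(X_1\otimes X_2)^{1/2}\Omega(X_1\otimes X_2)^{1/2}$. Such a product of Gaussian operators is Gaussian (see [SLW]). By stationarity, $\omega$ is a state with faithful marginals $X_i^{p_i}$. Its constant in Theorem 8 is $\|\Omega\|_*/\kappa$. This is finite, so it equals $1$, and $\omega$ satisfies (6). Condition (6) is preserved by tensor products, so $\|\Omega\otimes\Omega'\|_*=\|\Omega\|_*\|\Omega'\|_*$.

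*Channels.* Let $\mathbf N$ be the number operator and put $\mathcal N_\epsilon(X)=\mathcal N(e^{-\epsilon\mathbf N}Xe^{-\epsilon\mathbf N})$. The Choi operator of $\mathcal N_\epsilon$ is a multiple of a Gaussian state. Take $p_1=p$ and $p_2=q/(q-1)$. By the above, $\|\mathcal N_\epsilon\|_{p\to q}$ is determined by Gaussian inputs and is multiplicative.

The damping $X\mapsto e^{-\epsilon\mathbf N}Xe^{-\epsilon\mathbf N}$ preserves Gaussian operators and contracts $S_p$. Hence $\|\mathcal N_\epsilon\|_{p\to q}$ is at most the Gaussian supremum for $\mathcal N$. Also $\mathcal N_\epsilon(X)\to\mathcal N(X)$ in trace norm for trace-class $X$. Therefore $\|\mathcal N_\epsilon\|_{p\to q}\to\|\mathcal N\|_{p\to q}$ as $\epsilon\downarrow0$, and both assertions follow. ∎
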